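# Aschbacher's conjecture and the fundamental group of the $p$-subgroup complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Aschbacher's 1993 conjecture on the simple connectivity of $p$-subgroup complexes. This makes the theorem of Minian and Piterman on $\pi_1(\mathcal A_p(G))$ unconditional, and we compute the rank of its free factor. We also prove higher connectivity. If an elementary abelian $p$-group $A$ of rank $r$ acts on an arbitrary $p'$-group $N$, then $\mathcal A_p(N\rtimes A)$ is $(r-2-\lfloor r/6\rfloor)$-connected. It is Cohen–Macaulay if $r\le5$, and in every rank if $A$ induces no field automorphisms on the composition factors of $N$.

## 1. Introduction

Let $p$ be a prime. For a finite group $G$, let $\mathcal A_p(G)$ be the poset of nontrivial elementary abelian $p$-subgroups, identified with its order complex. Put $\Omega_1(G)=\langle x:x^p=1\rangle$ and $S_G=\Omega_1(G)/O_{p'}(\Omega_1(G))$.

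A *pair of rank $r$* is an elementary abelian group $A$ of order $p^r$ acting on a finite $p'$-group $N$. We write $X(A,N)=\mathcal A_p(N\rtimes A)$. This complex has dimension $r-1$.

### Previous results

Quillen [Q, Theorem 11.2] proved that **if $N$ is solvable, then $X(A,N)$ is Cohen–Macaulay, and in particular $(r-2)$-connected.** We call this Quillen's theorem. He asked whether solvability is needed; see also [Ma]. Pulkus and Welker [PW] used his theorem to decompose $\mathcal A_p(G)$ as a wedge when $G$ has a solvable normal $p'$-subgroup.

For nonsolvable $N$, Aschbacher [A] made the following conjecture.

**Aschbacher's conjecture.** *Let $G=AF^*(G)$, where $A$ is an elementary abelian $p$-group of rank at least $3$ and $F^*(G)$ is the direct product of the $A$-conjugates of a simple component $L$ of order prime to $p$. Then $\mathcal A_p(G)$ is simply connected.*

He proved it when $L$ is alternating, a Mathieu group, of Lie rank at least $2$, or $L_2(2^n)$. Aschbacher and Segev treated the Lyons group, and Segev [S] treated many groups of Lie rank one; see [MP, §4]. To my knowledge the general case has remained open. Minian and Piterman proved the following conditional result.

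**Theorem** [MP, Theorem 5.1]. *Assume Aschbacher's conjecture, and let $\mathcal A_p(G)$ be connected. Then $\pi_1\mathcal A_p(G)\cong\pi_1\mathcal A_p(S_G)*F$ with $F$ free. Moreover $\pi_1\mathcal A_p(S_G)$ is free, except possibly if $S_G$ is almost simple.*

Work on Quillen's contractibility conjecture, such as [D] and the recent preprint [O], shows that certain homology groups are nonzero. The questions here concern vanishing, and we do not use that work.

### New results

**Theorem A.** *For every pair of rank $r\ge3$, the complex $X(A,N)$ is simply connected. In particular, Aschbacher's conjecture is true.*

Let $N$ be a normal $p'$-subgroup of $G$ and put $\bar G=G/N$. For each $\bar E\in\mathcal A_p(\bar G)$, choose $E\in\mathcal A_p(G)$ mapping onto it. Let $c(\bar E)$ be the number of components of $\mathcal A_p(\bar G)_{>\bar E}$.

**Theorem B.** *Suppose $\mathcal A_p(G)$ is connected. For every normal $p'$-subgroup $N$,*
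$$\pi_1\mathcal A_p(G)\cong\pi_1\mathcal A_p(\bar G)*F,$$
*where $F$ is free of rank*
$$\sum_{|\bar E|=p}\big(|N:C_N(E)|-1\big)\big(c(\bar E)-1\big)+\sum_{\substack{|\bar E|=p^2\\ \bar E\text{ maximal}}}\Big(1+p\,|N:C_N(E)|-\sum_{1<B<E}|N:C_N(B)|\Big).$$
*The Minian–Piterman theorem holds unconditionally. Thus $\pi_1\mathcal A_p(G)$ is free whenever $S_G$ is not almost simple, for example whenever $G$ is $p$-solvable.*

Call a pair *twisted* if $NA$ has a nonabelian chief factor $L_1\times\dots\times L_n$, with the $L_i$ simple, such that some element of $A$ normalizes $L_1$ without centralizing it. Otherwise call it *untwisted*. A pair is untwisted if $p\nmid|\mathrm{Out}(L)|$ for every nonabelian composition factor $L$ of $N$.

**Theorem C.** *For every pair of rank $r\ge1$, the complex $X(A,N)$ is $(r-2-\lfloor r/6\rfloor)$-connected. It is homotopy Cohen–Macaulay if $r\le5$ or if the pair is untwisted.*

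This lifts the splitting of $\pi_1$ to the whole homotopy type in many cases.

**Corollary D.** *In Theorem B, suppose that $G$ has $p$-rank at most $5$, or that $p\nmid|\mathrm{Out}(L)|$ for every nonabelian composition factor $L$ of $N$. Then*
$$\mathcal A_p(G)\simeq\mathcal A_p(\bar G)\vee\bigvee_{\bar E\in\mathcal A_p(\bar G)}X(E,N)*\mathcal A_p(\bar G)_{>\bar E}.$$

We do not settle Quillen's question for twisted pairs of rank at least $6$. Apart from the quoted theorem of [MP], the classification of finite simple groups enters only through Lemma 2.3. We also use the odd order theorem.

## 2. Preliminaries

A space is *$n$-acyclic* if its reduced integral homology vanishes in degrees at most $n$. Every space is $(-2)$-acyclic, and $(-1)$-acyclic means nonempty. The join of an $a$-acyclic and a $b$-acyclic complex is $(a+b+2)$-acyclic. The join of a nonempty complex and a connected complex is simply connected. If $O_p(G)\ne1$, then $\mathcal A_p(G)$ is contractible [Q, Proposition 2.4]. So $X(A,N)$ is contractible if $A$ is not faithful on $N$.

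We use the following standard facts about a pair $(A,N)$.

* $N$ has an $A$-invariant Sylow subgroup for each prime.
* An invariant coset of an invariant subgroup contains a fixed point. In particular, fixed points lift from quotients.
* If $r\ge2$, then $N$ is generated by the groups $C_N(B)$ with $B\le A$ of order $p$.
* Each $E\in X(A,N)$ is $N$-conjugate to exactly one $B\le A$. The stabilizer of $B$ in $N$ is $C_N(B)$, and
$$X(A,N)_{>B}\cong X(A/B,C_N(B)).\tag{1}$$

The next lemma is a form of Quillen's fibre theorem. The proof is Barmak's [Ba].

**Lemma 2.1.** *Let $f:Y\to Z$ be a map of finite posets, and put $\Lambda_z=f^{-1}(Z_{\le z})*Z_{>z}$. If all $\Lambda_z$ are $n$-acyclic, then $f$ is an isomorphism on $\tilde H_i$ for $i\le n$. If all $\Lambda_z$ are simply connected, then $f$ is an isomorphism on $\pi_0$ and $\pi_1$.*

*Proof.* Extend the orders to $Y\sqcup Z$ by putting $y<z$ when $f(y)\le z$. This poset deformation retracts to $Z$. Delete the elements of $Z$ one at a time, in increasing order. The link of $z$ when it is deleted is $\Lambda_z$. So, up to homotopy, $Z$ is obtained from $Y$ by successively attaching cones on the $\Lambda_z$. ∎

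Suppose $M\trianglelefteq N$ is $A$-invariant. For the map $X(A,N)\to X(A,N/M)$, the complexes $\Lambda_z$ are isomorphic to
$$X(B,M)*X(A/B,C_{N/M}(B)),\qquad 1\ne B\le A.\tag{2}$$

The following device is also standard; compare [MP, §3].

**Lemma 2.2.** *Let $r\ge2$ and let $A_1$ have index $p$ in $A$. Let $Z\subseteq X(A,N)$ be downward closed and contain $X(A_1,N)$. Up to homotopy, $Z$ is obtained from $X(A_1,N)$ by attaching cones on the posets $Z_{>E}$, where $E\in Z$ has order $p$ and $E\not\le NA_1$. If these posets are $n$-acyclic, then $\tilde H_i(X(A_1,N))\to\tilde H_i(Z)$ is onto for $i\le n+1$.*

*Proof.* The subposet $\{E\in Z:E\cap NA_1\neq1\}$ deformation retracts to $X(A_1,N)$ by $E\mapsto E\cap NA_1$. The remaining elements have order $p$, so they are minimal and pairwise incomparable. ∎

**Lemma 2.3.** *Let $L$ be a nonabelian simple $p'$-group. Then $\mathrm{Aut}(L)$ has cyclic Sylow $p$-subgroups. If $\sigma\in\mathrm{Aut}(L)$ has order $p$, then $L$ has $\sigma$-invariant solvable subgroups $P^+$ and $P^-$, interchanged by some $w\in C_L(\sigma)$, such that*
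$$L=\langle T,\ C_{P^+}(\sigma),\ C_{P^-}(\sigma)\rangle,\qquad T=P^+\cap P^-.$$

*Proof.* The prime $p$ is odd, and we may assume it divides $|\mathrm{Out}(L)|$. Then $L$ is of Lie type. Primes dividing the orders of diagonal or graph automorphisms divide $|L|$. So the cyclic group of standard field automorphisms contains a Sylow $p$-subgroup of $\mathrm{Aut}(L)$ [GLS, §2.5]. After conjugating, $\sigma$ is a standard field automorphism.

Let $P^\pm$ be the standard opposite Borel subgroups. The elements interchanging them form a $\sigma$-invariant coset of $T$, which contains a fixed point $w$.

The group $L$ is generated by the root groups $U$ belonging to the simple (twisted) roots and their negatives. Each such $U$ is $\sigma$-invariant and lies in $P^+$ or $P^-$. We use their standard description [GLS, §2.4]. The Frattini quotient $U/\Phi(U)$ is the additive group of a finite field $k$, on which $\sigma$ acts as a field automorphism of order $p$. The torus of the corresponding rank one subgroup lies in $T$ and acts by multiplication by a subgroup $R\le k^\times$, as follows.

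* In type $A_1$, $R$ is the group of squares.
* In type ${}^2A_2$, $k=\mathbb F_{q^2}$ and $R=\{t^{2-q}:t\in k^\times\}$, of index $\gcd(3,q+1)$.
* In types ${}^2B_2$ and ${}^2G_2$, $R=k^\times$.

So $R$ has index at most $3$. Since $|k|\ge2^p\ge8$, the multiplicative group of a proper subfield has index at least $\sqrt{|k|}+1>3$. The additive span of $R$ is a subfield, so it equals $k$. Hence $T$ acts irreducibly on $U/\Phi(U)$.

The element $1\in k$ lifts to $C_U(\sigma)$. Therefore the $T$-conjugates of $C_U(\sigma)$ generate $U/\Phi(U)$, and so generate $U$. ∎

## 3. Proof of Theorem A

The arguments of Aschbacher and Segev use simply connected coset complexes of $L$. We need only a generating family of invariant subgroups of $L$, any two of which generate a proper subgroup.

Let $\tilde N$ be the colimit of the groups $C_N(B)$, for $1\ne B\le A$, along the inclusions $C_N(B')\le C_N(B)$ for $B\le B'$. Let $\iota_B:C_N(B)\to\tilde N$ and $\pi:\tilde N\to N$ be the natural maps.

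The cone $\mathcal A_p(A)$ is a strict fundamental domain for $N$ acting on $X=X(A,N)$. By the theory of simple complexes of groups [BH, II.12], $X$ is connected if and only if $\pi$ is onto, and simply connected if and only if $\pi$ is an isomorphism. In particular, $X$ is connected when $r\ge2$.

**Step 1: reductions.** These are as in [A] and [MP]. By Lemma 2.2, (1) and van Kampen's theorem, the result for rank $r-1\ge3$ implies it for rank $r$. So let $r=3$ and use induction on $|N|$.

Suppose $1<M<N$ is normal and $A$-invariant. The joins (2) are simply connected: if $B=A$ this is the induction hypothesis, and otherwise one factor is connected and the other is nonempty. The result then follows from Lemma 2.1 and induction.

By Quillen's theorem we may therefore assume that
$$N=\prod_{\omega\in\Omega}L_\omega,$$
where $A$ is faithful on $N$ and permutes the nonabelian simple groups $L_\omega$ transitively. Fix a factor $L$ and put $A_0=N_A(L)$. Since $A$ is abelian, $A_0$ is the stabilizer of every factor and acts faithfully on $L$. By Lemma 2.3, $|A_0|\le p$.

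**Step 2: generators of $\tilde N$.** Let $\mathcal B$ be the set of subgroups $B\le A$ of order $p$ with $B\ne A_0$. Each $B\in\mathcal B$ acts freely on $\Omega$. So $C_N(B)$ is generated by the images of the homomorphisms
$$d_B:L_\omega\to C_N(B),\qquad d_B(x)=\prod_{b\in B}x^b.$$
If $A_0\neq1$, then $A/A_0$ has rank $2$, so $C_N(A_0)$ is generated by the groups $C_N(D)$ with $D>A_0$ of order $p^2$. Each such $D$ contains a member of $\mathcal B$. In all cases, then, the groups $\iota_B(d_B(L_\omega))$ with $B\in\mathcal B$ generate $\tilde N$. In particular, $\tilde N$ is perfect.

**Step 3: lifting the factors.** Let $Q<N$ be a proper $A$-invariant subgroup. By induction, $Q$ is the colimit of the groups $C_Q(B)$. So there is a unique homomorphism $s_Q:Q\to\tilde N$ agreeing with $\iota_B$ on each $C_Q(B)$. These maps are compatible with inclusions, and $\pi s_Q$ is the inclusion of $Q$.

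Define a family $\mathcal K$ of $A_0$-invariant subgroups of $L$ as follows.

* If $A_0=1$, take all subgroups of order $2$.
* If $A_0=\langle\sigma\rangle\neq1$, take $T$, $C_{P^+}(\sigma)$ and $C_{P^-}(\sigma)$ from Lemma 2.3.

The family generates $L$. Any two members generate a proper subgroup: in the first case it is cyclic or dihedral, and in the second it lies in $P^+$, $P^-$ or $C_L(\sigma)$.

For an $A_0$-invariant $K\le L$, let $K_\omega$ be its unique $A$-conjugate in $L_\omega$, and put $K^\sharp=\prod_\omega K_\omega$. For $K\in\mathcal K$ and $x\in K_\omega$, put $\tilde x=s_{K^\sharp}(x)$. By compatibility, this does not depend on $K$. Let $\tilde L_\omega$ be the subgroup generated by all these $\tilde x$, for fixed $\omega$.

Take $K,K'\in\mathcal K$, $x\in K_\omega$ and $y\in K'_{\omega'}$, with $\omega\ne\omega'$. Then $x$ and $y$ are commuting elements of the proper $A$-invariant subgroup $Q=\langle K,K'\rangle^\sharp$. Applying $s_Q$ shows that $\tilde x$ and $\tilde y$ commute. Hence
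$$[\tilde L_\omega,\tilde L_{\omega'}]=1\qquad(\omega\ne\omega').\tag{3}$$
For $B\in\mathcal B$ and $x\in K_\omega$, the element $d_B(x)$ lies in $C_{K^\sharp}(B)$. Therefore
$$\iota_B(d_B(x))=\prod_{b\in B}\widetilde{x^b}.\tag{4}$$
By (4) and Step 2, the groups $\tilde L_\omega$ generate $\tilde N$.

**Step 4: $\ker\pi$ is central.** By (3), every element of $\ker\pi$ is a product of elements of the groups $\tilde L_\omega\cap\ker\pi$. Let $z=\tilde x_1\cdots\tilde x_n$ lie in $\tilde L_\omega\cap\ker\pi$, so that $x_1\cdots x_n=1$ in $L_\omega$.

Choose $B\in\mathcal B$ and apply $\iota_Bd_B$ to this relation. By (3) and (4),
$$\prod_{b\in B}z_b=1,\qquad z_b=\widetilde{x_1^b}\cdots\widetilde{x_n^b}\in\tilde L_{\omega b}.$$
So $z=z_1$ lies in the product of the groups $\tilde L_{\omega'}$ with $\omega'\ne\omega$. By (3), it centralizes $\tilde L_\omega$. Being in $\tilde L_\omega$, it also centralizes every other $\tilde L_{\omega'}$. Thus $z$ is central.

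**Step 5: $\ker\pi=1$.** For each prime dividing $|N|$, choose an $A$-invariant Sylow subgroup $Q$. It is proper, so $s_Q$ splits the central extension $\pi$ over $Q$. The class of the extension in $H^2(N;\ker\pi)$ therefore restricts to zero on a Sylow subgroup for each prime, and so it is zero. Hence $\tilde N\cong N\times\ker\pi$. Since $\tilde N$ is perfect, $\ker\pi=1$. ∎

## 4. Two homological lemmas

To prove Theorem C, we show that $N$ acts trivially on the first homology group that could be nonzero, and that this group has no coinvariants.

**Lemma 4.1.** *Let $Z$ and $X$ be finite posets. Let $\Gamma(z)\subseteq X$, for $z\in Z$, be subposets with $\Gamma(z)\subseteq\Gamma(z')$ whenever $z\le z'$. Suppose every $\Gamma(z)*Z_{>z}$ is $n$-acyclic. Then any two poset maps $f_0,f_1:Z\to X$ with $f_i(z)\in\Gamma(z)$ for all $z$ agree on $\tilde H_n$.*

*Proof.* Give $Y=\{(z,x):x\in\Gamma(z)\}$ the product order, and let $q:Y\to Z$ be the projection. The fibre $q^{-1}(Z_{\le z})$ deformation retracts to $\{z\}\times\Gamma(z)$ by $(z',x)\mapsto(z,x)$. By Lemma 2.1, $q$ is an isomorphism on $\tilde H_n$. Its two sections $z\mapsto(z,f_i(z))$ therefore agree on $\tilde H_n$. Now project to $X$. ∎

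**Lemma 4.2.** *Let $L$ be a perfect $p'$-group. Let $A$ have rank $m\ge1$ and act on $N=L^A$ by permuting the coordinates regularly. If $0\le i\le m-1$ and $X=X(A,N)$ is $(i-1)$-acyclic, then the coinvariants $\tilde H_i(X)_N$ vanish.*

*Proof.* By universal coefficients, it suffices to show that $\tilde H_i(X;k)_N=0$ for every algebraically closed field $k$.

Let $F$ be a contravariant functor from the poset of all subgroups of $A$ to $k$-vector spaces. It has an augmented chain complex $C(F)$, with
$$C_{-1}(F)=F(1),\qquad C_s(F)=\bigoplus_{1<B_0<\dots<B_s\le A}F(B_s).$$
The construction $F\mapsto C(F)$ is exact. Call $F$ *acyclic* if $C(F)$ has zero homology. For $D\le A$, let $k_D$ be the functor that is constantly $k$ on subgroups of $D$ and zero elsewhere. It is acyclic if $D\ne1$, because $\mathcal A_p(D)$ is a cone.

Put $F_j(B)=H_j(C_N(B);k)=H_j(L^{A/B};k)$. The equivariant homology spectral sequence [Br, VII.7] for the augmented chain complex of $X$ is
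$$E^1_{s,j}=C_s(F_j)\ \Longrightarrow\ H_{s+j}(N;\tilde C_*(X;k)).$$
Since $X$ is $(i-1)$-acyclic, the abutment in degree $i$ is $\tilde H_i(X;k)_N$. So it suffices to show that $F_j$ is acyclic for $j\le m$. We have $F_0=k_A$. In characteristic $p$ all other $F_j$ vanish, so assume $\operatorname{char}k\neq p$.

For $n\geq1$, let $J_n(B)$ be the space of functions $(A/B)^n\to k$. Let $I_n(B)$ be the subspace of functions vanishing on all tuples with a repeated entry. Both are functors under pullback. Decomposing by characters of $A^n$ gives
$$J_n=\bigoplus_{\chi_1,\dots,\chi_n}k_{\ker\chi_1\cap\dots\cap\ker\chi_n}.$$
So $J_n$ is acyclic for $n<m$.

Filter $J_n$ by the subfunctors of functions vanishing on tuples with fewer than $t$ distinct entries. Restriction to diagonals identifies the $t$-th quotient with a sum of copies of $I_t$, one for each partition of $\{1,\dots,n\}$ into $t$ blocks. By induction on $n$, the functor $I_n$ is acyclic for $n<m$. The symmetric group $S_n$ acts freely on tuples with distinct entries. Thus, for $n<m$, $C(I_n)$ is a bounded exact complex of free $kS_n$-modules, and hence is contractible over $kS_n$.

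Let $V=\tilde H_*(L;k)$. By the Künneth formula,
$$H_*(L^{A/B};k)=(k\oplus V)^{\otimes A/B}.$$
Filter this by the spans of the tensors with at least $n$ factors in $V$. A diagonal map sends $v\in V$ to the sum of the copies of $v$ in the individual positions, plus terms with at least two factors in $V$. So the filtration is functorial in $B$. For $n\ge1$ its $n$-th quotient is $V^{\otimes n}\otimes_{kS_n}I_n(B)$, with the usual graded signs, and this functor is acyclic if $n<m$.

Since $L$ is perfect, $V$ is concentrated in degrees at least $2$. In degree $j\le m$, only the quotients with $n\le m/2<m$ occur. So $F_j$ is acyclic. ∎

## 5. Untwisted pairs

If $(A,N)$ is untwisted, then so are $(B,M)$ and $(A,N/M)$, for $B\le A$ and $A$-invariant $M\trianglelefteq N$.

The pair $(A/B,C_N(B))$ is also untwisted. To see this, take $B$-fixed points in a chief series of $NA$ through $N$. A nonabelian factor has the form $L^\Omega$, with $A$ just permuting coordinates. Its fixed subgroup $L^{\Omega/B}$ has the same form.

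**Proposition 5.1.** *For an untwisted pair of rank $r$, the complex $X=X(A,N)$ is $(r-2)$-acyclic.*

*Proof.* Use induction on $|NA|$; we may assume $r\ge2$. By (2), Lemma 2.1 and Quillen's theorem, we may assume that $N$ is a nonabelian minimal normal subgroup of $NA$. We may also assume $A$ is faithful. As the pair is untwisted, $N=L^A$ with $L$ simple and $A$ permuting the factors regularly.

By (1), Lemma 2.2 and induction, $X$ is $(r-3)$-acyclic. Put $W=\tilde H_{r-2}(X)$.

Let $y$ lie in one simple factor of $N$. For $E\in X$ of rank $m$, put $\Gamma(E)=\mathcal A_p(\langle y,E\rangle)$. Since $E$ permutes the factors freely, the $E$-conjugates of $y$ generate an abelian group $V$, and $\langle y,E\rangle=VE$. So $\Gamma(E)$ is $(m-2)$-acyclic by Quillen's theorem. By (1) and induction, $X_{>E}$ is $(r-m-2)$-acyclic. Their join is therefore $(r-2)$-acyclic.

Both $E$ and $E^y$ lie in $\Gamma(E)$. By Lemma 4.1, $y$ acts trivially on $W$. Such elements generate $N$, so $W=W_N$. This is zero by Lemma 4.2. ∎

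## 6. Twisted pairs

Fix a nonabelian simple $p'$-group $L$ and $\sigma\in\mathrm{Aut}(L)$ of order $p$. Regard $L$ as a subgroup of $\mathrm{Aut}(L)$.

For $r\ge1$, let $A=A_1\times\langle\sigma\rangle$ have rank $r$, and let $N=L^{A_1}$. Here $A_1$ permutes the coordinates regularly and $\sigma$ acts on every coordinate. Identify $L$ with the factor at the identity, and write $X^r=X(A,N)$. By Lemma 2.3, every faithful twisted pair in which $N$ is minimal normal in $NA$ has this form.

**Proposition 6.1.** *The complex $X^r$ is $(r-3)$-acyclic for all $r$, and $(r-2)$-acyclic for $r\le5$.*

The groups $\langle y,E\rangle$ used in Section 5 need no longer be solvable, so we pass to subposets on which they are.

For $E\in X^r$, the set $E\cap N\sigma$ has at most one element. If that element exists, it is $N$-conjugate to $\sigma$, and it induces on $L$ an automorphism $\tau_E$ in the class $\sigma^L$. For $\Sigma\subseteq\sigma^L$, define
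$$X^r_\Sigma=\{E\in X^r:\ E\cap N\sigma=\varnothing\ \text{ or }\ \tau_E\in\Sigma\}.$$
This poset is downward closed and contains $X(A_1,N)$. It equals $X^r$ when $\Sigma=\sigma^L$. By Proposition 5.1, $X(A_1,N)$ is $(r-3)$-acyclic.

**Lemma 6.2.** *Let $E\in X^r_\Sigma$ have rank $m$. If $E\cap N\sigma=\varnothing$, then $(X^r_\Sigma)_{>E}\cong X^{r-m}_\Sigma$. Otherwise $(X^r_\Sigma)_{>E}$ is $(r-m-2)$-acyclic.*

*Proof.* Write $E=B^g$ with $B\le A$ and $g\in N$.

In the first case $\sigma\notin B$, so $B$ permutes the factors freely and $C_N(B)$ projects onto $L$. We can therefore choose $g$ with trivial $L$-coordinate. Conjugation by such a $g$ preserves $X^r_\Sigma$, so we may take $E=B$. The group $C_N(B)$ is a product of diagonal copies of $L$, one for each $B$-orbit of factors. Projection identifies the diagonal on the orbit of $L$ with $L$, compatibly with the action of every element of $C_N(B)\sigma$. So (1) restricts to the required isomorphism.

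In the second case $\sigma\in B$, and $(X^r_\Sigma)_{>E}=X^r_{>E}\cong X(A/B,C_N(B))$. Here $C_N(B)=C_L(\sigma)^{A/B}$, with the regular permutation action. This pair is untwisted, so Proposition 5.1 applies. ∎

The first claim of Proposition 6.1 follows by induction on $r$, the case $r=1$ being trivial. Indeed, by Lemma 6.2 the posets $X^r_{>E}$ with $|E|=p$ are $(r-4)$-acyclic. By Lemma 2.2, $\tilde H_i(X^r)$ is then a quotient of $\tilde H_i(X(A_1,N))=0$ for $i\le r-3$.

Call $\Sigma$ *$r$-good* if $X^s_\Sigma$ is $(s-2)$-acyclic for $1\le s\le r$. Thus $1$-good means nonempty. Lemmas 2.2 and 6.2 give:

**(5)** *If $r\ge2$ and $\Sigma$ is $(r-1)$-good, then $X^r_\Sigma$ is $(r-3)$-acyclic, and $\tilde H_{r-2}(X(A_1,N))\to\tilde H_{r-2}(X^r_\Sigma)$ is onto.*

If $\Sigma\subseteq\Sigma'$, the map in (5) for $\Sigma'$ factors through the one for $\Sigma$. By induction on $r$, every superset of an $r$-good set is $r$-good.

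Let $r\ge2$ and $K\le L$. Call $(\Sigma,K)$ *$r$-admissible* if $\Sigma$ is $(r-1)$-good and $\langle K,\tau\rangle$ is solvable for every $\tau\in\Sigma$. Put
$$\Sigma[K]=\{\tau^g:\ \tau\in\Sigma,\ g\in\langle K,\tau\rangle\}.$$

**Lemma 6.3.**

(a) *If some $(\Sigma,K)$ with $K\ne1$ is $r$-admissible, then $X^r$ is $(r-2)$-acyclic.*

(b) *If the $(\Sigma_i,K_i)$ are $r$-admissible and the $K_i$ generate $L$, then $\bigcup_i\Sigma_i[K_i]$ is $r$-good.*

*Proof.* Let $(\Sigma,K)$ be $r$-admissible and let $\Sigma[K]\subseteq\Sigma'\subseteq\sigma^L$. For $E\in X^r_\Sigma$ of rank $m$, write $\langle K,E\rangle=VE$, where $V$ is generated by the $E$-conjugates of $K$.

If $E\cap N\sigma=\varnothing$, then $V$ is a direct product of conjugates of $K$. Otherwise it is a direct product of conjugates of $L\cap\langle K,\tau_E\rangle$. In both cases $V$ is solvable, so $\Gamma(E)=\mathcal A_p(VE)$ is $(m-2)$-acyclic.

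Every member of $\Gamma(E)$ is $V$-conjugate to a subgroup of $E$, so $\Gamma(E)\subseteq X^r_{\Sigma'}$. By Lemma 6.2, $(X^r_\Sigma)_{>E}$ is $(r-m-2)$-acyclic. Lemma 4.1 now gives:

**(6)** *For $y\in K$, the maps $X^r_\Sigma\to X^r_{\Sigma'}$ given by $E\mapsto E$ and $E\mapsto E^y$ agree on $\tilde H_{r-2}$.*

(a) Take $\Sigma'=\sigma^L$, which is $(r-1)$-good. By (5), $X^r$ is $(r-3)$-acyclic. By (5) and (6), $K$ acts trivially on $W=\tilde H_{r-2}(X^r)$. The kernel of the action of $NA$ on $W$ is normal and meets the minimal normal subgroup $N$ nontrivially, so it contains $N$. By (5), $W$ is therefore a quotient of $\tilde H_{r-2}(X(A_1,N))_N$. This is zero by Lemma 4.2, applied with $m=r-1$ and $i=r-2$.

(b) Take $\Sigma'=\bigcup_i\Sigma_i[K_i]$, which is $(r-1)$-good. Let $H=\tilde H_{r-2}(X^r_\varnothing)$, a right $L$-module. For $\Theta\subseteq\sigma^L$, let $U_\Theta$ be the kernel of $H\to\tilde H_{r-2}(X^r_\Theta)$.

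Subgroups $E$ with different values of $\tau_E$ are incomparable. Hence
$$H_*(X^r_\Theta,X^r_\varnothing)=\bigoplus_{\tau\in\Theta}H_*(X^r_{\{\tau\}},X^r_\varnothing),\qquad\text{and so}\qquad U_\Theta=\sum_{\tau\in\Theta}U_{\{\tau\}}.$$
Fix $\tau\in\Sigma'$. By (a),
$$H=U_{\sigma^L}=\sum_{y\in L}U_{\{\tau\}}\,y.$$

Consider the set of $y\in L$ such that $hy-h\in U_{\Sigma'}$ for all $h\in H$. It is closed under products, and by (6) it contains every $K_i$. So it is all of $L$. Since $U_{\{\tau\}}\subseteq U_{\Sigma'}$, the last display gives $H=U_{\Sigma'}$.

Thus the map $H\to\tilde H_{r-2}(X^r_{\Sigma'})$ is zero. It is onto by (5), so its target vanishes. By (5) again, $\Sigma'$ is $r$-good. ∎

*End of the proof of Proposition 6.1.* Use the notation of Lemma 2.3. The set $\{\sigma\}$ is $1$-good. We apply Lemma 6.3(b) three times.

* **$r=2$.** Use $(\{\sigma\},T)$ and $(\{\sigma\},C_{P^\pm}(\sigma))$. This shows that $\sigma^T$ is $2$-good.
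* **$r=3$.** Use $(\sigma^T,P^+)$ and $(\sigma^T,T\langle w\rangle)$. We have $L=\langle P^+,w\rangle$. Since $w$ normalizes $T$ and commutes with $\sigma$, the group $T\langle w,\sigma\rangle$ is solvable and preserves $\sigma^T$. So $\sigma^{P^+}$ is $3$-good. Likewise $\sigma^{P^-}$ is $3$-good.
* **$r=4$.** Use $(\sigma^{P^+},P^+)$ and $(\sigma^{P^-},P^-)$. This shows that $\Sigma=\sigma^{P^+}\cup\sigma^{P^-}$ is $4$-good.

Hence $\sigma^L$ is $4$-good, which settles $r\le4$.

Finally, $(\Sigma,T)$ is $5$-admissible, because each $\langle T,\tau\rangle$ with $\tau\in\Sigma$ lies in $P^+\langle\sigma\rangle$ or $P^-\langle\sigma\rangle$. Also $T\ne1$, since otherwise Lemma 2.3 would give $L=C_L(\sigma)$. Lemma 6.3(a) settles $r=5$. ∎

## 7. Proofs of the remaining results

*Proof of Theorem C.* Put $g(r)=r-\lfloor r/6\rfloor=\lceil5r/6\rceil$. We show by induction on $|N|$ that $X(A,N)$ is $(g(r)-2)$-acyclic.

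Since $g(m)+g(r-m)\ge g(r)$, Lemma 2.1 and (2) reduce this to the case where $N$ is trivial or minimal normal in $NA$. We may assume $A$ is faithful. If the pair is untwisted, apply Proposition 5.1. Otherwise apply Proposition 6.1, noting that $g(r)=r$ for $r\le5$ and $g(r)\le r-1$ for $r\ge6$.

By Theorem A and the Hurewicz theorem, this acyclicity statement and that of Proposition 5.1 give the corresponding connectivity statements. For $r\le2$ there is no difference between them.

Lower intervals and open intervals in $X(A,N)$ are posets of proper nonzero subspaces of vector spaces. They are spherical by the Solomon–Tits theorem. Upper intervals are given by (1), and they inherit either hypothesis, $r\le5$ or untwisted. This proves the Cohen–Macaulay assertion. ∎

We now follow the method of [PW] and [MP], using this form of the wedge decomposition.

**Poset fibre theorem** [BWW, Theorem 1.1]. *Let $f:Y\to Z$ be a map of finite posets with $Z$ connected. Suppose that $f^{-1}(Z_{\le z})$ is $\dim f^{-1}(Z_{<z})$-connected for all $z$. Then*
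$$Y\simeq Z\vee\bigvee_{z\in Z}f^{-1}(Z_{\le z})*Z_{>z}.$$

The quotient map $f:\mathcal A_p(G)\to\mathcal A_p(\bar G)$ is onto, so its target is connected. If $\bar E$ has rank $m$, the fibre over $\le\bar E$ is $X(E,N)$, and the fibre over $<\bar E$ has dimension $m-2$. So the hypothesis at $\bar E$ says that $X(E,N)$ is $(m-2)$-connected.

*Proof of Corollary D.* By Theorem C, this hypothesis holds for every $\bar E$. ∎

*Proof of Theorem B.* If $G$ has $p$-rank $1$, both posets are single points, $N$ centralizes $E$, and the formula gives $0$. So assume the $p$-rank is at least $2$. By connectedness, $c(\bar E)\ge1$ whenever $|\bar E|=p$.

Restrict $f$ to subgroups of rank at most $3$. This changes neither fundamental group, because the omitted subgroups have simply connected lower intervals. It also leaves $c(\bar E)$ unchanged for $|\bar E|=p$, because the open interval between $\bar E$ and an omitted overgroup is connected. By Theorem A, the poset fibre theorem applies to the restricted map. The wedge summands contribute to $\pi_1$ as follows.

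* **Rank 1.** The summand is the join of $|N:C_N(E)|$ points with a complex having $c(\bar E)$ components. Its fundamental group is free of rank $(|N:C_N(E)|-1)(c(\bar E)-1)$.
* **Rank 2, $\bar E$ not maximal.** The summand is the join of a connected complex and a nonempty complex, so it is simply connected.
* **Rank 2, $\bar E$ maximal.** The summand is the connected graph $X(E,N)$. It has $|N:C_N(E)|+\sum_{1<B<E}|N:C_N(B)|$ vertices and $(p+1)|N:C_N(E)|$ edges. Its fundamental group is therefore free of the rank shown in the second sum.
* **Rank 3.** The summand is $X(E,N)$, which is simply connected by Theorem A.

Van Kampen's theorem gives the free product and the rank of $F$. Applying this to $\Omega_1(G)$ and $N=O_{p'}(\Omega_1(G))$ gives the decomposition over $S_G$.

Theorem A verifies the conjecture assumed in [MP, Theorem 5.1]. So $\pi_1\mathcal A_p(S_G)$ is free whenever $S_G$ is not almost simple. If $G$ is $p$-solvable, then $O_p(S_G)\ne1$, so $\mathcal A_p(S_G)$ is contractible and $\pi_1\mathcal A_p(G)$ is free of the stated rank. ∎
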